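\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\overline{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{An Inert Body in a Brownian Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A body is placed in an infinite Poisson gas of reflecting Brownian particles, and its velocity changes only through their collision local times, as in the models of Knight and White. We prove that in every dimension $d\geq2$, and for every mass and density, the rescaled path of the body converges to a nondegenerate Brownian motion. For a heavy body we derive the Langevin equation and Einstein's relation, with an explicit friction matrix. On the line the displacement has order $t^{1/4}$, and the limit is a fractional Brownian motion.
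\end{abstract}

\section{Introduction}

This paper is about the long-time behavior of $Y(t)$ in the infinite system
\begin{align*}
X_i(t)&=X_i(0)+B_i(t)+\int_0^t n(X_i-Y)\,dL_i,\qquad X_i(t)-Y(t)\in\cD,\\
V(t)&=V(0)-\kappa\sum_i\int_0^t n(X_i-Y)\,dL_i,\\
Y(t)&=\int_0^tV(s)\,ds.
\end{align*}
Here $D=\R^d\setminus K$, where $K$ is the closure of a nonempty bounded open set with $C^\infty$ boundary, and $n$ is the unit normal pointing into $D$. We assume that $D$ is connected if $d\geq2$, and that $K$ is an interval if $d=1$. The $B_i$ are independent standard Brownian motions. The local time $L_i$ is continuous, nondecreasing, and grows only when $X_i-Y\in\partial D$. The points $X_i(0)$ form a Poisson process of intensity $\rho>0$ in $D$, and $\kappa>0$ is a constant.

The set $Y(t)+K$ is a nonrotating body of mass $1/\kappa$, which takes up the momentum needed to reflect the particles. It has no noise and no friction of its own. The question is whether collisions alone make it perform Brownian motion.

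Knight \cite{knight} introduced this interaction for one Brownian particle on the line. White \cite{white} extended it to $\R^d$, placed an inert particle between two Brownian ones, and obtained an Ornstein--Uhlenbeck velocity in a shrinking interval. Bass, Burdzy, Chen and Hairer \cite{bbch} showed that for one particle in a bounded domain the stationary law is the product of a uniform and a Gaussian law. Finite systems under gravity are studied in \cite{bbd,bbe}. Barnes \cite{barnes} let the number of particles and the mass grow together, which makes the inert path deterministic. We know of no earlier limit theorem for an inert body of fixed mass in an infinite Brownian gas. For a Newtonian gas, the classical derivations \cite{holley,dgl} send the mass ratio to infinity.

Section 2 constructs the system. Seen from the body, it has a Poisson--Gaussian stationary law, and it is reversible up to the sign of the velocity.

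Section 3 contains the main result: for $d\geq2$ and all $\kappa$, $\rho$ and $K$, the process $\lambda^{-1/2}Y(\lambda t)$ converges to a Brownian motion with a positive definite covariance $\Sigma$. The theory of Kipnis and Varadhan \cite{kv,klo}, which covers tagged Brownian particles \cite{osada}, does not apply directly, because the symmetric part of the generator acts on the gas alone. For a Langevin particle in a random potential, Papanicolaou and Varadhan \cite{pv} separate functions that are even and odd in the velocity, and control the odd ones with the noise acting on the velocity. We borrow this splitting. In our case there is no such noise, and a body in a large void keeps its velocity for a long time. We therefore observe the system only in states that can be coupled with their velocity reversals, and show that the resulting chain satisfies Varadhan's sector condition \cite{varadhan}. Restricting to good states is a familiar device for random conductances; see \cite{mathieu}.

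In Section 4 we identify the friction matrix $\Gamma$ as $\rho$ times the hydrodynamic added mass of $K$. We prove that $\Sigma\geq\Gamma^{-1}$ for every mass. As $\kappa\to0$, the velocity converges to a solution of the Langevin equation with friction $\Gamma$, and $\Sigma\to\Gamma^{-1}$.

Section 5 treats the line, where the particles cannot pass the body. There $\lambda^{-1/4}Y(\lambda t)$ converges to a fractional Brownian motion whose law does not depend on the mass.

\section{Construction of the Infinite System}

We work in the frame of the body. With $x_i=X_i-Y$ and $k_i=\int n(x_i)\,dL_i$, the equations read
\begin{equation}\label{eq:sys}
x_i(t)=x_i(0)+B_i(t)-Y(t)+k_i(t),\qquad V(t)=V(0)-\kappa\sum_ik_i(t).
\end{equation}

\begin{nota}
We write $U_R=\{|x|<R\}$ and fix $r$ with $K\subset U_r$. A \emph{state} is a pair $\xi=(\eta,v)$, where $\eta$ is an unlabeled configuration in $\cD$ with $\sum_{x\in\eta}e^{-|x|}<\infty$ and $v\in\R^d$. Its \emph{flip} is $\xi^*=(\eta,-v)$. The state at time $t$ is $\xi(t)=(\eta(t),V(t))$, where $\eta(t)=\{x_i(t)\}$. Let $\pi$ be the product of the Poisson law of intensity $\rho$ on $D$ and the Gaussian law $N(0,\frac\kappa2I)$.

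The \emph{history} on $[0,T]$ consists of $V$ and the unordered collection of paths $(x_i,k_i)$. It determines the $B_i$. The \emph{reversal} $\Theta_T$ replaces $V(t)$, $x_i(t)$, $k_i(t)$ by
\[ -V(T-t),\qquad x_i(T-t),\qquad k_i(T)-k_i(T-t). \]
\end{nota}

\begin{thm}\label{thm:exist}
From every initial state, \eqref{eq:sys} has a pathwise unique adapted solution up to the time $T_\infty$ at which $Y$ becomes unbounded, and $\xi(t)$ is a Markov process. If $\xi(0)$ has law $\pi$, then $T_\infty=\infty$ a.s., the process is stationary, and $\Theta_T$ preserves the law of the history on $[0,T]$.
\end{thm}

We use the following result of Lions and Sznitman \cite{ls} and Saisho \cite{saisho}. It also holds when $\R^d$ is replaced by a torus containing $K$.

\begin{thm}[The Skorohod problem]\label{thm:sk}
For each continuous $w:[0,T]\to\R^d$ with $w(0)\in\cD$ there is a unique pair $(x,L)$ such that $x=w+k\in\cD$ and $k=\int n(x)\,dL$, where $L$ is continuous, nondecreasing, zero at time $0$, and grows only when $x\in\partial D$. The map $w\mapsto(x,k)$ is continuous in the uniform norm, and $L(T)$ is bounded on compact sets of paths $w$.
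\end{thm}

\begin{lem}\label{lem:lip}
Let $(x,L)$ and $(x',L')$ correspond to $w$ and $w+h$, where $h$ is absolutely continuous and $h(0)=0$. Then
\[ |x'(t)-x(t)|+|k'(t)-k(t)|\leq3e^{C_0(L(t)+L'(t))}\int_0^t|\dot h|\,ds, \]
where $C_0$ depends only on $K$.
\end{lem}
\begin{proof}
Smoothness gives $(y-x)\cdot n(x)\geq-C_0|y-x|^2$ for $x\in\partial D$ and $y\in\cD$. So $z=x'-x=h+k'-k$ satisfies
\[ d|z|^2\leq2|z||\dot h|\,dt+2C_0|z|^2(dL+dL'). \]
Now apply Gronwall's inequality.
\end{proof}

\begin{lem}\label{lem:finite}
With $N<\infty$ particles, in $\R^d$ or on a torus, \eqref{eq:sys} has a unique global solution. On $[0,T]$ its law is equivalent to that of $N$ independent reflected Brownian motions $x_i=x_i(0)+\tilde B_i+k_i$, with density
\begin{equation}\label{eq:girs}
\exp\Big(-\sum_i\int_0^TV\cdot d\tilde B_i-\frac N2\int_0^T|V|^2ds\Big),\qquad V=V(0)-\kappa\sum_ik_i.
\end{equation}
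\end{lem}
\begin{proof}
Given a continuous $V$, let $k_i[V]$ be the term $k$ for the path $x_i(0)+B_i-\int V$. By Theorem \ref{thm:sk} and Lemma \ref{lem:lip}, on a short time interval the map $V\mapsto V(0)-\kappa\sum k_i[V]$ is a contraction of the functions that stay within distance $1$ of $V(0)$. This gives a unique adapted solution for as long as $V$ is bounded.

Take a smooth $\psi$ of bounded support with $\partial_n\psi=1$ on $\partial D$. By It\^o's formula,
\[ L_i(t)=\psi(x_i(t))-\psi(x_i(0))-\int_0^t\nabla\psi\cdot dB_i-\int_0^t\Big(\frac12\Delta\psi-\nabla\psi\cdot V\Big)ds. \]
Since $|V|\leq|V(0)|+\kappa\sum L_i$, Gronwall's inequality rules out explosion. Thus $\int_0^T|V|^2ds$ is finite under both laws, and Girsanov's theorem gives \eqref{eq:girs}, as in \cite{bbch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Fix $R$ and $T$. By Borel--Cantelli, only finitely many of the free paths $x_i(0)+B_i$ enter $U_{R+r}$ before time $T$. The other particles cannot touch the body while $|Y|\leq R$. By Lemma \ref{lem:finite}, for all large $N$ the systems formed by the first $N$ particles have the same $V$ until time $T$ or until $|Y|$ reaches $R$, and any solution of the infinite system agrees with them. This proves existence and uniqueness up to $T_\infty$. The Markov property follows from uniqueness.

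Next consider $N$ particles on a torus, with independent uniform positions and $V(0)\sim N(0,\frac\kappa2I)$. We have
\[ \sum_i\int_0^T V\cdot dk_i=-\frac{|V(T)|^2-|V(0)|^2}{2\kappa}. \]
Take as reference measure the product of Lebesgue measure for $V(0)$ and the law of $N$ stationary reflected Brownian motions. By \eqref{eq:girs}, the density of the history is a constant times
\[ \exp\Big(-\frac{|V(0)|^2+|V(T)|^2}{2\kappa}-\sum_i\int_0^TV\cdot dx_i-\frac N2\int_0^T|V|^2ds\Big). \]
The integrals are pathwise, since $V$ has bounded variation, and this expression is unchanged by $\Theta_T$. So is the reference measure. Indeed, stationary reflected Brownian motion is reversible together with its local time, the relation $V=V(0)-\kappa\sum k_i$ is preserved, and $V(0)$ is replaced by a translate of $-V(0)$. The torus system is therefore invariant under $\Theta_T$, and in particular stationary. The same holds when $N$ is Poisson.

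Finally, let $\xi(0)$ have law $\pi$. Run the system on the torus of side $\ell$, using the particles that start in $[-\ell/2,\ell/2)^d$ and the same $B_i$. By stationarity, $E\sup_{t\leq T}|Y(t)|$ is bounded in $\ell$. So with probability tending to $1$, the following hold on $[0,T]$: the body stays in $U_{\ell/16}$, these particles all have $|B_i|\leq\ell/16$, and no other free path enters $U_{\ell/4}$. On this event no particle reaches another periodic copy of the body, and the torus solution, completed by the free paths, solves the infinite system. Hence $T_\infty>T$ a.s. Moreover, $V$ and the paths that come within any fixed distance of the body are the same in both systems with probability tending to $1$. Invariance under $\Theta_T$ passes to the limit, and it implies that $\xi(T)$ has law $\pi$.
\end{proof}

From now on $\xi(0)$ has law $\pi$ unless we say otherwise.

\section{The Invariance Principle in $\R^d$}

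In this section and the next, $d\geq2$.

\begin{thm}\label{thm:main}
For every $\kappa>0$, $\rho>0$ and $K$ there is a positive definite matrix $\Sigma$ with the following property. If the law of $\xi(0)$ is absolutely continuous with respect to $\pi$, then as $\lambda\to\infty$ the process $\lambda^{-1/2}Y(\lambda t)$ converges weakly in $C([0,\infty),\R^d)$ to Brownian motion with covariance $\Sigma$. Under $\pi$, also $t^{-1}E[Y(t)Y(t)^{T}]\to\Sigma$.
\end{thm}

The proof is given at the end of the section, except for the positivity of $\Sigma$, which is part of Theorem \ref{thm:einstein}.

\subsection{Forward and backward martingales}

\begin{nota}
Let $\cC$ be the smooth functions on $\cD$ with bounded support. For $h\in\cC$ put
\[ \br h=\sum_ih(x_i)-\rho\int_Dh. \]
Then $E\br h=0$ and $E\br h^2=\rho\int h^2$, and functions with disjoint supports give independent variables.

A \emph{field} $J=(J_i)$ is a finite sum of families $J_i=F(\xi)j(x_i)$, where $j\in\cC^d$ and $F$ is a polynomial in $v$ and finitely many $\br h$. It is \emph{tangential} if each $j$ has $j\cdot n=0$ on $\partial D$. A vector field $j$ is identified with the field $J_i=j(x_i)$. We put $\dv J=\sum_i\dv_{x_i}J_i$ and $\|J\|^2=E\sum_i|J_i|^2$, and
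\[ M^J(t)=\sum_i\int_0^tJ_i\cdot dB_i,\qquad \hat M^J(t)=M^J(t)\circ\Theta_t. \]
\end{nota}

The process $M^J$ is a martingale with $EM^J(t)^2=t\|J\|^2$. For $t\leq T$ we have $\hat M^J(t)=(M^J(T)-M^J(T-t))\circ\Theta_T$. By Doob's inequality, the suprema of $|M^J|$ and $|\hat M^J|$ over $[0,T]$ have $L^2$ norm at most $4\sqrt T\|J\|$.

The next lemma adapts the decomposition of Lyons and Zheng \cite{lz}.

\begin{lem}\label{lem:lz}
If $J(\xi^*)=\pm J(\xi)$, then
\begin{equation}\label{eq:lz1}
M^J(t)\pm\hat M^J(t)=-\int_0^t\dv J\,ds-2\sum_i\int_0^tJ_i\cdot dk_i.
\end{equation}
If $f(\eta)$ is a polynomial in finitely many $\br h$, $\nabla f$ is the field $(\nabla_{x_i}f)$, and $\mathcal Df=\sum_i\nabla_{x_i}f$, then
\begin{equation}\label{eq:lz2}
f(\eta(t))-f(\eta(0))=\tfrac12\big(M^{\nabla f}(t)-\hat M^{\nabla f}(t)\big)-\int_0^tV\cdot\mathcal Df\,ds.
\end{equation}
\end{lem}
\begin{proof}
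Only finitely many particles are involved on $[0,t]$. Reversal changes the sign of the increments of $x_i$ and $Y$, but not of $k_i$. By \eqref{eq:sys}, an increment $\delta B_i$ therefore becomes $-\delta B_i-2\,\delta k_i$.

The It\^o sums for $M^J(t)$ converge in probability, and so do their compositions with $\Theta_t$. The latter are sums of terms $\mp J_i\cdot(\delta B_i+2\,\delta k_i)$, with $J_i$ evaluated at right endpoints. Changing to left endpoints produces the covariation $\int\dv J\,ds$. This proves \eqref{eq:lz1}.

By It\^o's formula, the left side of \eqref{eq:lz2} equals
\[ M^{\nabla f}(t)+\frac12\int_0^t\dv\nabla f\,ds+\sum_i\int_0^t\nabla_{x_i}f\cdot dk_i-\int_0^tV\cdot\mathcal Df\,ds. \]
Now use \eqref{eq:lz1} with the plus sign.
\end{proof}

\begin{lem}\label{lem:div}
If $\ell>r$ and $g\in\cC$ has support in $U_\ell$ and integral zero, then $g=\dv j$ for a tangential $j\in\cC^d$ with support in $U_\ell$.
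\end{lem}
\begin{proof}
Integrating along normal lines and cutting off, we find a tangential $j_0$, supported near $\partial D$, with $\dv j_0=g$ in a neighborhood of $\partial D$. Then $g-\dv j_0$ has integral zero and compact support in the connected open set $D\cap U_\ell$. Such a function is the divergence of a smooth vector field with compact support in that set \cite[Chapter III]{galdi}.
\end{proof}

\begin{lem}\label{lem:decomp}
Let $\varphi\in\cC$, $b=\rho\int_D\nabla\varphi$, and $\varepsilon>0$. There are $f\in L^2(\pi)$ and an $L^2$ limit $M$ of martingales $M^J$ such that
\begin{equation}\label{eq:decomp}
b\cdot Y(t)=f(\xi(0))-f(\xi(t))+M(t)-M(t)\circ\Theta_t
\end{equation}
and
\[ 2\|M(1)\|_2\leq\Big(\rho\int_D|\nabla\varphi|^2\Big)^{1/2}+\varepsilon+C\sqrt\kappa, \]
where $C$ does not depend on $\kappa$. Every $b\in\R^d$ arises from some $\varphi$.
\end{lem}
\begin{proof}
Call $F(\eta)$ a \emph{divergence} if it is the $L^2$ limit of $\dv J^m$ for a $\|\cdot\|$-Cauchy sequence of tangential fields that do not depend on $v$. Apply \eqref{eq:lz1} to the odd fields $v_\nu J^m$, where $v_\nu$ is a coordinate of $v$. In the limit,
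\begin{equation}\label{eq:odd}
-\int_0^tV_\nu F\,ds=M'(t)-M'(t)\circ\Theta_t,\qquad\|M'(1)\|_2=C_F\sqrt\kappa,
\end{equation}
where $M'=\lim M^{v_\nu J^m}$. If $j$ is tangential, then $\br{\dv j}$ is a divergence. If also $h$ and $j$ have disjoint supports, then $\br h\br{\dv j}$ is the divergence of the field $J_i=\br hj(x_i)$, and $\|J\|=\rho\|h\|_2\|j\|_2$.

Choose smooth probability densities $\alpha$ and $\beta$ supported within distance $1/2$ of $2e_1$ and $-8e_1$, respectively. Put $\alpha_\ell(x)=\ell^{-d}\alpha(x/\ell)$, and define $\beta_\ell$ likewise. Take $\ell>r$ so large that $\varphi$ is supported in $U_\ell$.

We claim that $\br{\alpha_\ell}\br{\beta_\ell}$ is a divergence. Write $\alpha-\alpha_2=\dv p$ and $\beta-\beta_2=\dv q$, where $p$ and $q$ are smooth and compactly supported in the half-spaces $\{x\cdot e_1>1\}$ and $\{x\cdot e_1<-1\}$. By scaling,
\[ \br{\alpha_\ell}\br{\beta_\ell}-\br{\alpha_{2\ell}}\br{\beta_{2\ell}}
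=\br{\alpha_\ell-\alpha_{2\ell}}\br{\beta_\ell}+\br{\alpha_{2\ell}}\br{\beta_\ell-\beta_{2\ell}} \]
is the divergence of a tangential field of norm at most $C\ell^{1-d}$. Since $d\geq2$, these norms are summable over the scales $\ell,2\ell,4\ell,\dots$. Also $\br{\alpha_\ell}\br{\beta_\ell}\to0$ in $L^2$ as $\ell\to\infty$. The claim follows.

Now set $f=\br\varphi(1-\br{\beta_\ell}/\rho)$. Since $\mathcal D\br\varphi=b+\br{\nabla\varphi}$ and $\mathcal D\br{\beta_\ell}=\br{\nabla\beta_\ell}$,
\begin{align*}
\mathcal Df-b={}&\br{\nabla\varphi-b\beta_\ell/\rho}-\rho^{-1}\br{\nabla\varphi-b\alpha_\ell/\rho}\br{\beta_\ell}\\
&-\rho^{-2}b\,\br{\alpha_\ell}\br{\beta_\ell}-\rho^{-1}\br\varphi\br{\nabla\beta_\ell}.
\end{align*}
Every component of every term is a divergence. For the first two terms use Lemma \ref{lem:div}, noting for the second that $\beta_\ell$ vanishes on $U_{4\ell}$. For the third use the claim, and for the fourth use $\partial_\nu\beta_\ell=\dv(\beta_\ell e_\nu)$.

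Adding \eqref{eq:odd} over the components of $\mathcal Df-b$ and using \eqref{eq:lz2}, we obtain \eqref{eq:decomp} with $M=\frac12M^{\nabla f}+M'$, where $\|M'(1)\|_2\leq C\sqrt\kappa$. Furthermore,
\[ \|\nabla f\|^2=\Big(\rho+\int\beta_\ell^2\Big)\int|\nabla\varphi|^2+\int\varphi^2\int|\nabla\beta_\ell|^2, \]
which tends to $\rho\int|\nabla\varphi|^2$ as $\ell\to\infty$. This gives the bound.

Finally, $b=-\rho\int_{\partial D}\varphi\,n$. Taking $\varphi=a\cdot n$ on $\partial D$ and varying $a$ gives every $b$, because $\int_{\partial D}nn^T$ is positive definite.
\end{proof}

\subsection{Coupling two states}

We show next that the gas can make the body forget its velocity. Control arguments are also used for irreducibility in \cite{bbch}. Here we must match the position of the body as well, so that the distant particles agree exactly.

\begin{lem}\label{lem:control}
Let $x=x_0+B+k$ be reflected Brownian motion in $D$, and let $O$ be an open ball with closure in $D$. Lebesgue measure on $O\times\R^{2d}$ is absolutely continuous with respect to the law of
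\[ F(B)=\Big(x(1),\ k(1),\ \int_0^1k(s)\,ds\Big). \]
\end{lem}
\begin{proof}
Each vector $\pm e_\nu$ is the normal $n$ at some point of $\partial D$, namely one where $\pm x\cdot e_\nu$ is maximal on $K$. Take $4d$ disjoint closed intervals $I_m\subset(0,1)$ with equally spaced midpoints $t_m$. Choose points $p_m\in\partial D$ whose normals $n_m$, in the $\nu$-th group of four, are $e_\nu,-e_\nu,-e_\nu,e_\nu$. The vectors $(n_m,(1-t_m)n_m)$ span $\R^{2d}$ and sum to zero. So for each $A$ there are affine functions $c_m(\theta)$, positive for $|\theta|\leq A$, such that
\[ \sum_mc_m(\theta)\,\big(n_m,(1-t_m)n_m\big)=\theta. \]
Let $k_\theta$ start at $0$ and have derivative $c_m(\theta)n_m/|I_m|$ on $I_m$ and $0$ elsewhere. Let $\gamma_z$ be a Lipschitz path in $\cD$ that starts at $x_0$, rests at $p_m$ during $I_m$, goes to the center of $O$, and then moves linearly to $z\in\overline O$. Only the last segment depends on $z$.

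For $q=(z,\theta)$ in $Q=\overline O\times\{|\theta|\leq A\}$, put $h_q=\gamma_z-x_0-k_\theta$. The Skorohod problem for $x_0+h_q$ is solved by $\gamma_z$ and $k_\theta$, so $F(h_q)=q$. Also $h_q$ is a Lipschitz path that depends affinely on $q$.

For a continuous $w$ with $w(0)=0$, put $F_w(q)=F(w+h_q)$. This map is Lipschitz on $Q$ by Lemma \ref{lem:lip}. Given $\varepsilon>0$, continuity and compactness give $|F_w(q)-q|\leq\varepsilon$ on $Q$ whenever $\sup|w|$ is small enough. For such $w$, the image $F_w(Q)$ contains the set $Q_\varepsilon$ of points at distance more than $\varepsilon$ from $Q^c$. Indeed, for $y\in Q_\varepsilon$, Brouwer's theorem gives a fixed point of $q\mapsto y+q-F_w(q)$.

Suppose that $P(F(B)\in S)=0$ for a Borel set $S$. By the Cameron--Martin theorem, $P(F_B(q)\in S)=0$ for every $q$. By Fubini's theorem, $F_w^{-1}(S)$ is Lebesgue null for Wiener-almost every $w$, and hence for some $w$ with $\sup|w|$ as small as required. Lipschitz maps send null sets to null sets, so $S\cap Q_\varepsilon$ is null. Let $\varepsilon\to0$ and $A\to\infty$.
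\end{proof}

Let $P(\xi,\cdot)$ be the law of $\xi(1)$ on the event $\{T_\infty>1\}$, starting from $\xi$. Call two states \emph{related} if their configurations are infinite, lie in $D$, and can be labeled so that $x_i=x_i'$ for all but finitely many $i$. The velocities are arbitrary.

\begin{lem}\label{lem:couple}
If $\xi$ and $\xi'$ are related, then $P(\xi,\cdot)$ and $P(\xi',\cdot)$ are not mutually singular.
\end{lem}
\begin{proof}
First let particle $1$ be a reflected Brownian motion without drift, and put $V=v-\kappa k_1$ and $Y=\int V$. By Lemma \ref{lem:control}, the law of $(x_1(1),V(1),Y(1))$ dominates Lebesgue measure on $O\times\R^{2d}$. The same is true starting from $(x_1',v')$, so the two laws are not singular. They remain so when restricted to $\{\sup_{t\leq1}|Y|\leq R\}$, for some finite $R$.

Choose $N$ so that $x_i=x_i'$ and $|x_i|>R+r$ for all $i>N$. Add independent reflected Brownian motions for the particles $2,\dots,N$, and restrict to the event that they do not touch $\partial D$ by time $1$. On that event each endpoint has a strictly positive density on $D$, because $D$ is connected. So, restricted to these events, the two laws of
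\[ \Xi=(x_1(1),\dots,x_N(1),V(1),Y(1)) \]
are not singular. By Lemma \ref{lem:finite}, the same holds for the two true $N$-particle systems.

With positive probability, independently of these systems, none of the paths $x_i+B_i$ with $i>N$ enters $U_{R+r}$ by time $1$. This is because the entrance probabilities are summable and each is less than $1$. On this event and the previous ones, the infinite system consists of the $N$-particle system and free particles, with $x_i(1)=x_i+B_i(1)-Y(1)$ for $i>N$. Thus in both cases $\xi(1)$ is the same function of $\Xi$ and $(B_i(1))_{i>N}$. Images of nonsingular measures under a common map are nonsingular.
\end{proof}

\begin{lem}\label{lem:erg}
The stationary chain $\xi(0),\xi(1),\xi(2),\dots$ is ergodic.
\end{lem}
\begin{proof}
Let $f$ be the indicator of an invariant set. For $\xi$ in a set of full $\pi$-measure, $P(\xi,\cdot)$ is concentrated on $\{f=f(\xi)\}$. By Lemma \ref{lem:couple}, $f$ takes the same value at related states in this set.

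Let $\mathcal G_R$ be generated by the number of points in $U_R$ and the configuration outside $U_R$. Resampling $\xi$ given $\mathcal G_R$ produces a related state with law $\pi$. Hence $f$ is $\mathcal G_R$-measurable up to null sets. If $g$ is bounded and depends only on $v$ and the points in a bounded set, then $E[g\mid\mathcal G_R]\to Eg$ as $R\to\infty$, by the Poisson approximation to the binomial law. So $E[fg]=Ef\,Eg$ for all such $g$, and $f$ is constant.
\end{proof}

\subsection{The chain of returns}

Let $c(\xi)$ be the total mass of $P(\xi,\cdot)\wedge P(\xi^*,\cdot)$. By Lemma \ref{lem:couple}, $c>0$ almost everywhere. Fix $\delta>0$ so that $G=\{c\geq\delta\}$ has positive measure. This set is invariant under the flip.

Let $\tau_0<\tau_1<\cdots$ be the nonnegative integer times at which $\xi\in G$, and put $\zeta_l=\xi(\tau_l)$. Write $P_G$ and $E_G$ for the law and expectation given $\xi(0)\in G$. Under $P_G$, the histories on the intervals $[\tau_l,\tau_{l+1}]$ form a stationary ergodic sequence, and $\zeta_l$ is a Markov chain. The event $\{\tau_0=0,\ \tau_1=m\}$ is invariant under $\Theta_m$. Hence $\Theta=\Theta_{\tau_1}$ preserves the $P_G$-law of the history on $[0,\tau_1]$. It sends $(\zeta_0,\zeta_1,Y(\tau_1))$ to $(\zeta_1^*,\zeta_0^*,-Y(\tau_1))$.

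\begin{lem}\label{lem:l2}
$E_G\sup_{t\leq\tau_1}|Y(t)|^2<\infty$.
\end{lem}
\begin{proof}
If $h_m\geq0$ is a fixed functional of the history on $[m-1,m]$, Kac's formula states that $E_G\sum_{m=1}^{\tau_1}h_m=Eh_1/\pi(G)$. Apply it to the squared increments of the martingale $M$ in \eqref{eq:decomp}. With Doob's inequality, this gives $\max_{m\leq\tau_1}|M(m)|\in L^2(P_G)$. The same follows for
\[ M(m)\circ\Theta_m=(M(\tau_1)-M(\tau_1-m))\circ\Theta. \]
The maxima of $f(\xi(m))^2$ and $(\int_{m-1}^m|V|\,ds)^2$ over $1\leq m\leq\tau_1$ are at most the corresponding sums, which are integrable by Kac's formula. Now use \eqref{eq:decomp} for each coordinate of $Y$.
\end{proof}

Until the end of the section, $\|\cdot\|$ is the norm of $L^2(P_G)$. For square integrable $h$ on $G$, put $\Delta h=h(\zeta_1)-h(\zeta_0)$. The next lemma is the sector condition.

\begin{lem}\label{lem:sector}
There is a constant $C$ such that
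\begin{equation}\label{eq:sector}
|E_G[W\,h(\zeta_0)]|\leq C\|W\|\,\|\Delta h\|
\end{equation}
for all $h$, whenever $W$ is a coordinate of $Y(\tau_1)$ or $W=\Delta g$ for some $g$.
\end{lem}
\begin{proof}
Split $h=h_e+h_o$ into its even and odd parts under the flip. By invariance under $\Theta$, both $\|\Delta h_e\|$ and $\|\Delta h_o\|$ are at most $\|\Delta h\|$.

The transition kernel of $\zeta$ is $P$ followed by the kernel of first entrance into $G$. So its values at $\xi$ and $\xi^*$ have a common part of mass at least $\delta$, for almost every $\xi\in G$. Integrate the inequality
\[ 4h_o(\xi)^2\leq2(h_o(\xi)-h_o(\zeta))^2+2(h_o(\xi^*)-h_o(\zeta))^2 \]
in $\zeta$ against this common part, and then in $\xi$. We obtain
\begin{equation}\label{eq:poinc}
\|h_o(\zeta_0)\|\leq\delta^{-1/2}\|\Delta h_o\|.
\end{equation}

Suppose that $W\circ\Theta=-W$. Then $E_G[Wh_e(\zeta_0)]=-E_G[Wh_e(\zeta_1)]$, so this quantity equals $-\frac12E_G[W\Delta h_e]$. Together with \eqref{eq:poinc}, this proves \eqref{eq:sector} for such $W$. That covers the coordinates of $Y(\tau_1)$, and also $W=\Delta g_e$. For the odd part of $g$, stationarity gives
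\[ E_G[\Delta g_o\,h(\zeta_0)]=-E_G[g_o(\zeta_1)\,\Delta h], \]
and we apply \eqref{eq:poinc} to $g_o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The passage from \eqref{eq:sector} to a martingale approximation is essentially Varadhan's \cite{varadhan}. We include it, since our increments are not functions of the state.

Let $\mathcal H$ be the closure of $\{\Delta h\}$ in $L^2(P_G)$. Inequality \eqref{eq:sector} extends to all $W\in\mathcal H$. So $\mathcal E(W,\Delta h)=-E_G[Wh(\zeta_0)]$ extends to a bounded bilinear form on $\mathcal H$, and $\mathcal E(W,W)=\frac12\|W\|^2$. Let $Z$ be a coordinate of $Y(\tau_1)$. By Lemmas \ref{lem:l2} and \ref{lem:sector} and the Lax--Milgram theorem, there is $W\in\mathcal H$ with $\mathcal E(W,\Delta h)=E_G[Zh(\zeta_0)]$ for all $h$. In other words,
\[ E_G[Z+W\mid\zeta_0]=0. \]

For $W\in\mathcal H$, let $W_l$ be its value on the $l$-th step of the chain, and put
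\[ \sigma(W)=\limsup_{N\to\infty}N^{-1/2}\Big\|\max_{m\leq N}\Big|\sum_{l\leq m}W_l\Big|\,\Big\|. \]
We claim that the seminorm $\sigma$ vanishes on $\mathcal H$. It vanishes on each $\Delta u$, because $N^{-1/2}\max_{m\leq N}|u(\zeta_m)|\to0$ in $L^2$. So it suffices to show that $\sigma(W)\leq C\|W\|$.

By \eqref{eq:sector} and the Riesz theorem, there is $W'\in\mathcal H$ with $\|W'\|\leq C\|W\|$ and $E_G[Wh(\zeta_0)]=-E_G[W'\Delta h]$ for all $h$. Define $u$ by $u(\zeta_1)=E_G[W'\mid\zeta_1]$. Then
\[ W=\big(W-W'+u(\zeta_0)\big)+\big(W'-u(\zeta_1)\big)+\Delta u. \]
The first term has mean zero given $\zeta_0$, and the second has mean zero given $\zeta_1$. They generate a forward and a backward martingale, and Doob's inequality gives $\sigma(W)\leq C\|W\|$. This proves the claim.

Doing this for each coordinate, we find a martingale $\mathcal M$ with stationary ergodic square integrable increments such that
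\[ N^{-1/2}\max_{m\leq N}|Y(\tau_m)-\mathcal M_m|\to0 \]
in $P_G$-probability. By Lemma \ref{lem:l2}, the largest oscillation of $Y$ over the first $N$ intervals $[\tau_l,\tau_{l+1}]$ is $o(\sqrt N)$ a.s. Also $\tau_m/m\to1/\pi(G)$ a.s. The martingale invariance principle now gives the stated convergence under $P_G$, with $\Sigma=\pi(G)E_G[\mathcal M_1\mathcal M_1^T]$.

If the initial law is absolutely continuous with respect to $\pi$, then $\tau_0<\infty$ a.s., and the law of $\zeta_0$ is absolutely continuous with respect to $\pi$ restricted to $G$. Such a change in the law of $\zeta_0$ preserves the martingale property and convergence in probability. It also preserves the conditional variance and Lindeberg conditions, which hold a.s.\ by the ergodic theorem. So the limit is the same.

Finally, under $\pi$ the variables $M(t)^2/t$, $t\geq1$, with $M$ as in \eqref{eq:decomp}, are uniformly integrable, since $M$ has stationary square integrable increments. By \eqref{eq:decomp} so are the variables $|Y(t)|^2/t$, and the covariances converge.
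\end{proof}

\begin{rem}
The theorem concerns initial laws with a density with respect to $\pi$. We do not claim convergence from almost every fixed initial state.
\end{rem}

\section{Friction and the Einstein Relation}

We recall the Helmholtz decomposition in an exterior domain \cite[Chapters II and III]{galdi}. The space $L^2(D)^d$ is the orthogonal sum of the closure of $\{\nabla\varphi:\varphi\in\cC\}$ and the closure of the smooth divergence-free vector fields with compact support in $D$.

For $a\in\R^d$, let $\mathcal J_a$ be the set of $j\in\cC^d$ with $\dv j=0$ in $D$ and $j\cdot n=a\cdot n$ on $\partial D$. It is not empty. If $\chi$ is a cutoff equal to $1$ near $K$, it contains the field with components $(d-1)^{-1}\sum_\mu\partial_\mu[\chi(a_\nu x_\mu-a_\mu x_\nu)]$. Let $u_a$ be the projection of $j\in\mathcal J_a$ on the closure of the gradients. Integration by parts gives
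\begin{equation}\label{eq:ua}
\int_Du_a\cdot\nabla\varphi=a\cdot\int_D\nabla\varphi,\qquad\varphi\in\cC,
\end{equation}
so $u_a$ does not depend on $j$. It is the potential flow of an ideal fluid around $K$, when $K$ moves with velocity $a$. Define $\Gamma$ by
\[ a\cdot\Gamma b=\rho\int_Du_a\cdot u_b. \]
This is $\rho$ times the added mass matrix of $K$. It is positive definite, since $u_a=0$ forces $a\cdot n\equiv0$ by \eqref{eq:ua}.

By construction, $u_a$ is an $L^2$ limit both of fields in $\mathcal J_a$ and of gradients $\nabla\varphi$. By \eqref{eq:ua}, $\nabla\varphi\to u_a$ implies $\rho\int\nabla\varphi\to\Gamma a$.

\begin{thm}\label{thm:einstein}
For every $\kappa>0$ we have $\Sigma\geq\Gamma^{-1}$. With $\rho$ and $K$ fixed, $\Sigma\to\Gamma^{-1}$ as $\kappa\to0$.
\end{thm}
\begin{proof}
For $j\in\mathcal J_a$ we have $j(x_i)\cdot dk_i=a\cdot dk_i$. So \eqref{eq:lz1} becomes
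\begin{equation}\label{eq:force}
M^j(s)+\hat M^j(s)=\frac2\kappa\,a\cdot(V(s)-V(0)).
\end{equation}
By reversal, $E[\hat M^j(s)V(s)]=-E[M^j(s)V(0)]=0$. Multiply \eqref{eq:force} by $V(s)$, take expectations, and integrate over $s\in[0,t]$. Since $M^j$ is a martingale, this gives
\[ E[M^j(t)Y(t)]=ta-\frac2\kappa E[(a\cdot V(0))\,Y(t)]=ta+O(\sqrt t). \]
By the Cauchy--Schwarz inequality, $(a\cdot b)^2\leq(b\cdot\Sigma b)\,\rho\int|j|^2$ for all $b$. Letting $j\to u_a$ and taking $a=\Gamma^{-1}b$, we get $b\cdot\Sigma b\geq b\cdot\Gamma^{-1}b$.

In the other direction, Lemma \ref{lem:decomp} shows that $\Sigma$ stays bounded as $\kappa\to0$. It also shows that every limit point $\Sigma_0$ satisfies $b\cdot\Sigma_0b\leq\rho\int|\nabla\varphi|^2$, where $b=\rho\int\nabla\varphi$. Letting $\nabla\varphi\to u_a$ gives $\Gamma a\cdot\Sigma_0\Gamma a\leq a\cdot\Gamma a$ for all $a$. Hence $\Sigma_0\leq\Gamma^{-1}$.
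\end{proof}

\begin{rem}
For a ball, $\Gamma=\rho\,\mathrm{vol}(K)I/(d-1)$. This agrees with the drag computed in \cite{sb} for a sphere pulled slowly through a dilute suspension in $\R^3$.
\end{rem}

\subsection{The Langevin equation as $\kappa\to0$}

The next result shows that $\Gamma$ is the friction felt by a heavy body. It is the counterpart, for an infinite gas, of White's Ornstein--Uhlenbeck limit \cite{white}.

\begin{thm}\label{thm:ou}
As $\kappa\to0$, the process $V^\kappa(t)=\kappa^{-1/2}V(t/\kappa)$ converges weakly to the stationary solution of
\[ dV^0=-\Gamma V^0\,dt+\Gamma^{1/2}dB. \]
\end{thm}
\begin{proof}
Fix $T$, and call a process \emph{negligible} if its supremum over $[0,T]$ tends to $0$ in $L^1$ as $\kappa\to0$. We first show that for $h\in\cC$ the processes
\begin{equation}\label{eq:negl}
\kappa\int_0^{t/\kappa}\br h\,ds,\qquad\sqrt\kappa\int_0^{t/\kappa}V\br h\,ds,\qquad\sqrt\kappa\,\br h(t/\kappa)
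\end{equation}
are negligible.

By Lemma \ref{lem:div}, $h=\dv j+\beta_\ell\int h$ with $j$ tangential and $\beta_\ell$ as in Lemma \ref{lem:decomp}. By \eqref{eq:lz1}, applied to $j$ and to $v_\nu j$, the term $\dv j$ contributes $O(\sqrt\kappa)$ to the first two processes. The other term contributes at most $CT\|\beta_\ell\|_2$, which is small for large $\ell$. For the third process, \eqref{eq:lz2} and Burkholder's inequality bound $\sup_{t\leq1}|\br h|$ in $L^4$, uniformly in $\kappa\leq1$. By stationarity, the supremum over $[0,T/\kappa]$ is $O(\kappa^{-1/4})$ in $L^4$.

Now take $j\in\mathcal J_a$ and $\varphi\in\cC$, and put $b=\rho\int\nabla\varphi$. Combining \eqref{eq:force} with \eqref{eq:lz2} for $f=\br\varphi$, we get
\begin{align*}
\frac1\kappa\,a\cdot(V(t)-V(0))+b\cdot Y(t)={}&M^{\nabla\varphi}(t)+\tfrac12\big(M^{j-\nabla\varphi}(t)+\hat M^{j-\nabla\varphi}(t)\big)\\
&-\br\varphi(t)+\br\varphi(0)-\int_0^tV\cdot\br{\nabla\varphi}\,ds.
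\end{align*}
Replace $t$ by $t/\kappa$ and multiply by $\sqrt\kappa$. The second line becomes negligible by \eqref{eq:negl}. Therefore
\[ a\cdot\Big(V^\kappa(t)-V^\kappa(0)+\Gamma\int_0^tV^\kappa ds\Big)-\sqrt\kappa\,M^{\nabla\varphi}(t/\kappa) \]
is the sum of a negligible process and one whose supremum has $L^1$ norm at most $C_T(\|j-\nabla\varphi\|_2+|b-\Gamma a|)$. This bound is as small as we like when $j$ and $\nabla\varphi$ are close to $u_a$.

By \eqref{eq:negl} again, the covariation of two martingales $\sqrt\kappa M^{\nabla\varphi}(t/\kappa)$ and $\sqrt\kappa M^{\nabla\varphi'}(t/\kappa)$ tends to $\rho t\int\nabla\varphi\cdot\nabla\varphi'$. Let $a$ run through a basis and apply the martingale invariance principle. It follows that $V^\kappa-V^\kappa(0)+\Gamma\int V^\kappa ds$ converges to $\Gamma^{1/2}B$, jointly with $V^\kappa(0)\sim N(0,\frac12I)$, and that $B$ is independent of the initial value. Since $V^\kappa$ is a continuous function of this pair, the theorem follows.
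\end{proof}

\begin{rem}
The integral of $V^0$ has long-time covariance $\Gamma^{-1}$. So Theorem \ref{thm:einstein} says that the limits of long time and large mass commute. The mass times the velocity variance is $\frac12$, and in the limit the diffusion coefficient $\frac12\Sigma$ is this temperature divided by the friction. This is Einstein's relation.
\end{rem}

\section{An Inert Particle between Two Gases on the Line}

Now let $d=1$. This is the arrangement of \cite[Section 4]{white}, with infinitely many Brownian particles on each side.

\begin{thm}\label{thm:line}
For every $\kappa>0$ and $\rho>0$, the process $\lambda^{-1/4}Y(\lambda t)$ converges weakly in $C([0,\infty),\R)$, as $\lambda\to\infty$, to the centered Gaussian process with covariance
\[ \frac1{\rho\sqrt{2\pi}}\big(\sqrt t+\sqrt{t'}-\sqrt{|t-t'|}\big). \]
\end{thm}

The limit is the one found for a tagged Brownian particle by Harris \cite{harris}; see also \cite{dgl2}. As in \cite{dgl2,ps}, we compare the displacement with the current across the origin. The additional point here is that the two sides push on the body with forces whose sum is $-\kappa^{-1}dV$ in the sense of \eqref{eq:sys}, and this sum has little effect on the current.

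Cut $K$ out of the line, so that the body is a point. Then $\eta(t)$ is a Poisson process on $\R$, and $X_i=x_i+Y$ satisfies $dX_i=dB_i+dk_i$. The term $k_i$ changes only when $X_i=Y$, and each particle stays on its own side.

Let $\Phi$ be the standard normal distribution function and $p_u$ the $N(0,u)$ density. Define
\[ H_t=\sum_i\Big[\Phi\Big(\frac{X_i(0)}{\sqrt{t+1}}\Big)-1_{\{X_i(0)>0\}}\Big],\qquad
N_t=\sum_i\int_0^tp_{t-s+1}(X_i(s))\,dB_i(s). \]
For each $t$, the variable $N_t$ is the terminal value of a martingale in $s$. Write $[N_t,N_{t'}]$ for the total covariation of two such martingales.

\begin{lem}\label{lem:current}
For every $m\geq4$ there is $C$ such that $\|Y(t)\|_m\leq Ct^{1/4}$ for all $t\geq0$. For $2\leq t\leq t'$,
\begin{gather*}
\|\rho Y(t)-H_t-N_t\|_m\leq Ct^{1/6},\\
\Big\|[N_t,N_{t'}]-\rho\int_0^tp_{t+t'-2s+2}(0)\,ds\Big\|_{m/2}\leq Ct^{1/3}.
\end{gather*}
\end{lem}
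\begin{proof}
Let $\omega(x)=\eta((0,x])-\rho x$ for $x\geq0$, and $\omega(x)=-\eta((x,0])-\rho x$ for $x<0$. By Doob's inequality on dyadic intervals,
\[ A(\eta)=\sup_x\frac{|\omega(x)|}{(1+|x|)^{2/3}} \]
has moments of all orders. Put $S=\sup_{s\leq t}\|Y(s)\|_m$, which is finite because $V$ is stationary and Gaussian. Let $t\geq2$.

The function $\Phi(x/\sqrt{t-s+1})$ solves the backward heat equation. Apply It\^o's formula to each particle, subtract the indicator that the particle lies to the right of the body, and sum. The sums converge because of the Gaussian tails, and only finitely many $k_i$ are nonzero. Since $\sum dk_i=-\kappa^{-1}dV$,
\begin{equation}\label{eq:cur}
\sum_{x\in\eta(t)}\big[\Phi(x+Y(t))-1_{\{x>0\}}\big]=H_t+N_t-\frac1\kappa\int_0^tp_{t-s+1}(Y(s))\,dV(s).
\end{equation}
We estimate the terms in turn.

Integration by parts shows that the left side equals
\[ \rho Y(t)-\int p_1(x+Y(t))\,\omega(x)\,dx. \]
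The integral is at most $CA(\eta(t))(1+|Y(t)|)^{2/3}$ in absolute value. By H\"older's inequality its $L^m$ norm is at most $C(1+S^{2/3})$.

In the last term of \eqref{eq:cur}, integrate by parts in time. Since $\dot Y=V$, $|\partial_up_u|\leq Cu^{-3/2}$ and $|p_u'|\leq C/u$, its $L^m$ norm is at most $C\log t$.

The variable $H_t$ is a centered Poisson integral, and each of its cumulants is $O(\sqrt t)$. So $\|H_t\|_m\leq Ct^{1/4}$.

Finally, put $u=t-s+1$ and $g=p_u\,p_{t'-s+1}$. Then $\int|g'|\leq C/u$ and $\int|g'(z)|(1+|z|)^{2/3}dz\leq Cu^{-2/3}$. Integrating by parts against $\omega$,
\[ \Big|\sum_ig(X_i(s))-\rho\int g\Big|\leq CA(\eta(s))\big(u^{-2/3}+u^{-1}|Y(s)|^{2/3}\big). \]
Here $\int g=p_{t+t'-2s+2}(0)$. Integrating over $s$, we see that the covariation differs from its stated main term by at most $C(t^{1/3}+S^{2/3}\log t)$ in $L^{m/2}$. By Burkholder's inequality,
\[ \|N_t\|_m\leq C\big(t^{1/4}+S^{1/3}\sqrt{\log t}\big). \]

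Insert these bounds in \eqref{eq:cur} at all times in $[2,t]$, and use $\|Y(s)\|_m\leq Cs$ for $s\leq2$. The result is
\[ S\leq C\big(t^{1/4}+S^{1/3}\sqrt{\log t}+S^{2/3}\big). \]
Hence $S\leq Ct^{1/4}$, and all the assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
The process $Y$ has stationary increments. So the first bound of Lemma \ref{lem:current}, with $m>4$, gives tightness by Kolmogorov's criterion. By the second bound, it remains to find the finite-dimensional limits of $\lambda^{-1/4}(H_{\lambda t}+N_{\lambda t})$.

The variables $\lambda^{-1/4}H_{\lambda t}$ are Poisson integrals whose higher cumulants tend to zero. They are therefore asymptotically jointly Gaussian. By Plancherel's theorem, the limiting covariance is
\[ \frac\rho{2\pi}\int_\R\frac{(1-e^{-t\theta^2/2})(1-e^{-t'\theta^2/2})}{\theta^2}\,d\theta=\frac\rho{\sqrt{2\pi}}\big(\sqrt t+\sqrt{t'}-\sqrt{t+t'}\big). \]
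By the third bound, $\lambda^{-1/2}[N_{\lambda t},N_{\lambda t'}]$ converges in probability to the constant
\[ \frac\rho{\sqrt{2\pi}}\big(\sqrt{t+t'}-\sqrt{|t-t'|}\big). \]
The central limit theorem for continuous martingales shows that the variables $\lambda^{-1/4}N_{\lambda t}$ are asymptotically jointly Gaussian with this covariance. They are also asymptotically independent of the $H_{\lambda t}$, which are determined at time $0$. Adding the two covariances and dividing by $\rho^2$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bbe} S. Banerjee, A. Budhiraja and B. Estevez, \emph{The inert drift Atlas model}, arXiv:2202.05893.

\bibitem{bbd} S. Banerjee, K. Burdzy and M. Duarte, \emph{Gravitation versus Brownian motion}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{55} (2019), 1531--1565.

\bibitem{barnes} C. Barnes, \emph{Hydrodynamic limit and propagation of chaos for Brownian particles reflecting from a Newtonian barrier}, Ann. Appl. Probab. \textbf{30} (2020), 1582--1613.

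\bibitem{bbch} R. F. Bass, K. Burdzy, Z.-Q. Chen and M. Hairer, \emph{Stationary distributions for diffusions with inert drift}, Probab. Theory Related Fields \textbf{146} (2010), 1--47.

\bibitem{dgl} D. D\"urr, S. Goldstein and J. L. Lebowitz, \emph{A mechanical model of Brownian motion}, Comm. Math. Phys. \textbf{78} (1981), 507--530.

\bibitem{dgl2} D. D\"urr, S. Goldstein and J. L. Lebowitz, \emph{Asymptotics of particle trajectories in infinite one-dimensional systems with collisions}, Comm. Pure Appl. Math. \textbf{38} (1985), 573--597.

\bibitem{galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, second ed., Springer, 2011.

\bibitem{harris} T. E. Harris, \emph{Diffusion with ``collisions'' between particles}, J. Appl. Probab. \textbf{2} (1965), 323--338.

\bibitem{holley} R. Holley, \emph{The motion of a heavy particle in an infinite one dimensional gas of hard spheres}, Z. Wahrsch. Verw. Gebiete \textbf{17} (1971), 181--219.

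\bibitem{kv} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. \textbf{104} (1986), 1--19.

\bibitem{knight} F. B. Knight, \emph{On the path of an inert object impinged on one side by a Brownian particle}, Probab. Theory Related Fields \textbf{121} (2001), 577--598.

\bibitem{klo} T. Komorowski, C. Landim and S. Olla, \emph{Fluctuations in Markov Processes}, Springer, 2012.

\bibitem{ls} P.-L. Lions and A.-S. Sznitman, \emph{Stochastic differential equations with reflecting boundary conditions}, Comm. Pure Appl. Math. \textbf{37} (1984), 511--537.

\bibitem{lz} T. J. Lyons and W. A. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque \textbf{157--158} (1988), 249--271.

\bibitem{mathieu} P. Mathieu, \emph{Quenched invariance principles for random walks with random conductances}, J. Stat. Phys. \textbf{130} (2008), 1025--1046.

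\bibitem{osada} H. Osada, \emph{An invariance principle for Markov processes and Brownian particles with singular interaction}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{34} (1998), 217--248.

\bibitem{pv} G. Papanicolaou and S. R. S. Varadhan, \emph{Ornstein--Uhlenbeck process in a random potential}, Comm. Pure Appl. Math. \textbf{38} (1985), 819--834.

\bibitem{ps} M. Peligrad and S. Sethuraman, \emph{On fractional Brownian motion limits in one dimensional nearest-neighbor symmetric simple exclusion}, ALEA \textbf{4} (2008), 245--255.

\bibitem{saisho} Y. Saisho, \emph{Stochastic differential equations for multi-dimensional domain with reflecting boundary}, Probab. Theory Related Fields \textbf{74} (1987), 455--477.

\bibitem{sb} T. M. Squires and J. F. Brady, \emph{A simple paradigm for active and nonlinear microrheology}, Phys. Fluids \textbf{17} (2005), 073101.

\bibitem{varadhan} S. R. S. Varadhan, \emph{Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{31} (1995), 273--285.

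\bibitem{white} D. White, \emph{Processes with inert drift}, Electron. J. Probab. \textbf{12} (2007), 1509--1546.

\end{thebibliography}

\end{document}
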